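\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\EE}{\mathbb E}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cs}{\operatorname{cs}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\Top}{\operatorname{Top}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thm}{Theorem}
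\renewcommand{\thethm}{\Alph{thm}}
\numberwithin{equation}{section}

\title[Smooth structures on hyperbolic four-manifolds]{Periodic ends and smooth structures on hyperbolic four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Casson--Sullivan invariant of a homeomorphism from a smooth $4$-manifold to a closed oriented hyperbolic $4$-manifold $X$ vanishes on every integral homology class. If $H_1(X;\Z)$ has no $2$-torsion, all smooth structures on $X$ are therefore concordant, contrary to the prediction of high-dimensional smoothing theory. The proof encodes a smooth structure in a family of manifolds with periodic ends, and studies $SU(3)$ instantons on their non-smooth compactifications. It depends on a new index theorem for such families.
\end{abstract}

\maketitle

\section{Introduction}
The subject of this paper is the classification of smooth structures on closed hyperbolic $4$-manifolds up to concordance.

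A homeomorphism $f: X' \to X$ of closed smooth manifolds identifies their topological tangent bundles. The first obstruction to making this identification stably linear is the Casson--Sullivan invariant
\[
\cs(f)\, \in\, H^3(X;\Z/2).
\]
In dimension four it vanishes exactly when the two smooth structures are \emph{concordant}, that is, when they extend to a smooth structure on $X \times [0,1]$; see \cite[Essay IV]{KS} and \cite{FQ}. In dimensions five and higher, every class in $H^3(X;\Z/2)$ is realized by a piecewise linear structure on $X$. For oriented $4$-manifolds, Galvin \cite{galvin} proved that every class is realized after taking the connected sum with one copy of $S^2 \times S^2$, and that no stabilization is needed for a number of finite fundamental groups.

The simplest case with infinite fundamental group is $X = S^1 \times S^3$. There the problem is whether a fake $S^1 \times S^3$ can have a cross-section with non-zero Rohlin invariant. Mrowka, Ruberman and Saveliev \cite{MRS1} proposed to attack it with gauge theory and Taubes' theory of periodic ends \cite{taubes2}, and went on to develop an index theorem for end-periodic operators \cite{MRS2}. We use periodic ends to answer the corresponding question for all oriented hypersurfaces in all closed oriented hyperbolic $4$-manifolds.

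\begin{thm}\label{T:main}
Let $X$ be a closed oriented hyperbolic $4$-manifold and $f: X' \to X$ a homeomorphism from a smooth manifold. Then $\cs(f)$ evaluates to zero on $H_3(X;\Z)$. In particular, if $H_1(X;\Z)$ has no $2$-torsion then all smooth structures on $X$ are concordant, and $X'$ is smoothly s-cobordant to $X$.
\end{thm}

The second statement follows from the first by the universal coefficient theorem, because $H_1(X;\Z)$ and $H_2(X;\Z)$ have isomorphic torsion subgroups.

We deduce Theorem \ref{T:main} from a result about families of $4$-spheres. A \emph{rough sphere} is a metric $4$-sphere $\Sigma$, smooth away from a closed set of measure zero, such that $\Sigma \times \R$ is bi-Lipschitz equivalent to $S^4 \times \R$. We do not ask that $\Sigma$ itself be a Lipschitz manifold. Precise definitions are in Section \ref{S:rough}. Over $S^4$ there is a unique topological $\R^4$-bundle $\xi_0$ of order two, and its Kirby--Siebenmann class is not zero.

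\begin{thm}\label{T:family}
Let $B$ be a closed connected spin $4$-manifold. Pull $\xi_0$ back by a map $B \to S^4$ of degree one, and let $\E \to B$ be the fiberwise one-point compactification. Then $\E$ cannot be given the structure of a bundle of rough spheres.
\end{thm}

\subsection{An outline of the proof}
The universal cover of $X$ is a hemisphere of $S^4$. We replace its smooth structure by the one lifted from $X'$, shrinking the fundamental domains as they approach the equator. The result is a rough sphere on which $\pi_1(X)$ acts. For each point $y$ of a hypersurface $Y \subset X'$, we remove a ball from each hemisphere and stack infinitely many copies of what is left. This produces a manifold with two periodic ends, whose two-point compactification is again a rough sphere. Varying $y$ and using the covering translation, we obtain a bundle of rough spheres over $Y \times S^1$. If $\cs(f)$ is not zero on $Y$, this bundle is the one ruled out by Theorem \ref{T:family}.

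To prove Theorem \ref{T:family}, we consider the $SU(2)$ instantons of charge one on the fibers whose center of mass is at the origin. After a perturbation they form a closed smooth spin $4$-manifold $N$, which maps to $B$ with odd degree. Let $u \in H^4(N)$ be the second Chern class of the universal bundle along the section at infinity. The fiber homotopy type of $\E$ forces
\[
u[N]\; \equiv\; 6 \pmod{12}.
\]
On the other hand, $N$ is the reducible locus in a compact moduli space of $SU(3)$ instantons. This makes a characteristic number of its virtual normal bundle vanish. Our index theorem identifies that number as $\frac 23\, u[N]$, and we have a contradiction.

\subsection{Examples and earlier work}
Theorem \ref{T:main} has content whenever $b_1(X) > 0$, and $b_1(X)$ can be arbitrarily large \cite{millson}. For instance, the Davis manifold has $H_1(X;\Z) = \Z^{24}$; see \cite{RT}. Exactly one of the $2^{24}$ isotopy classes of smooth structures on its product with $\R$ therefore contains a product structure. Galvin's theorem shows that Theorem \ref{T:main} becomes false for $X \,\#\, (S^2 \times S^2)$. In dimension six, Ontaneda \cite{ontaneda} realized non-zero Casson--Sullivan invariants on hyperbolic manifolds even by negatively curved manifolds.

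Three things are not proved here. We say nothing about those classes in $H^3(X;\Z/2)$ which are reductions of torsion classes. We need $f$ to be a homeomorphism, and not just a homotopy equivalence. Finally, we do not claim that $X'$ is diffeomorphic to $X$; exotic closed aspherical $4$-manifolds do exist \cite{DHHRS}.

Our function spaces are those of Donaldson and Sullivan \cite{DS}, who developed Yang--Mills theory on quasiconformal $4$-manifolds. Rough spheres are closer to the self-similar spaces of Semmes \cite{semmes} and come with no quasiconformal charts, so we prove the analytic results we need. For Lipschitz manifolds, the index theorem for the signature operator is due to Teleman \cite{teleman}; see also \cite{CST}. Our proof combines Kirby's torus trick \cite{KS} with families of flat bundles as in Lusztig \cite{lusztig} and Gromov \cite{gromov}, and with a mapping cone argument in the spirit of Hilsum and Skandalis \cite{HS}. The use of $SU(3)$ is modeled on the non-abelian monopole cobordism of Pidstrigach and Tyurin \cite{PT}.

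\subsection{Organization}
Section \ref{S:rough} introduces rough spheres and a way to construct them. In Section \ref{S:periodic} we build the end-periodic family and reduce Theorem \ref{T:main} to Theorem \ref{T:family}. Section \ref{S:complex} sets up the Fredholm theory, and Section \ref{S:index} contains the index theorem. Theorem \ref{T:family} is proved in Section \ref{S:proof}, except for two analytic statements which are left to Section \ref{S:estimates}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Rough spheres}\label{S:rough}

\subsection{Definitions}
A \emph{rough manifold} is a closed oriented topological $4$-manifold $M$ with the following additional data:
\begin{enumerate}
\item a distance function for which $M \times \R$ is locally bi-Lipschitz equivalent to $\R^5$;
\item a smooth structure on an open set $M^\circ \subset M$ of full $4$-dimensional Hausdorff measure.
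\end{enumerate}
We require that $M^\circ$ carry a continuous Riemannian metric which is locally bi-Lipschitz equivalent to the distance function, with a uniform constant. A measurable Riemannian metric is \emph{admissible} if it is uniformly equivalent to such a metric. A \emph{rough sphere} is a rough manifold $\Sigma$, homeomorphic to $S^4$, for which there is a bi-Lipschitz homeomorphism
\[
\Phi: \Sigma \times \R \to S^4 \times \R.
\]

A \emph{bundle of rough spheres} over a compact smooth manifold $B$ is a fiber bundle $\E \to B$ with fiber $\Sigma$ whose transition maps preserve orientation, are uniformly bi-Lipschitz, and restrict to diffeomorphisms of $\Sigma^\circ$ depending smoothly on $b \in B$. Its fibers are to carry admissible metrics which, in each local trivialization, depend continuously on $b$ in the $L^\infty$ norm.

A continuous function on $\E$ is \emph{tame} if it is uniformly Lipschitz on the fibers and its fiberwise differential is continuous in $b$ with respect to convergence in measure. A partition of unity shows that tame functions are dense among continuous ones. Tame maps to smooth manifolds and tame vector bundles are defined in the same way.

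\subsection{Changing the smooth structure of a Kleinian manifold}
We will use the following theorem of Sullivan \cite{sullivan}; a detailed account is in Tukia and V\"ais\"al\"a \cite{TV}.

\begin{theorem}\label{T:sullivan}
Let $\phi: P \to P'$ be a homeomorphism of Lipschitz $5$-manifolds without boundary, which is locally bi-Lipschitz near a closed set $C$. For any continuous $\ep: P \to (0,\infty)$, there is a locally bi-Lipschitz homeomorphism which is $\ep$-close to $\phi$ and agrees with $\phi$ near $C$.
\end{theorem}

Given a compact set $K$, one can apply the theorem to a relatively compact neighborhood of $K$, with $\ep$ tending to zero at its frontier. Thus $\phi$ can be made locally bi-Lipschitz near $C \cup K$ by a change with compact support.

Let $L \subset S^4$ be either a round $3$-sphere or a pair of points. Let $\Lambda$ be a group of orientation preserving M\"obius transformations acting freely, properly and cocompactly on $\Delta = S^4 - L$. Write $\varrho(x)$ for the spherical distance from $x$ to $L$. Up to a bounded factor, $\gamma \in \Lambda$ scales lengths at $x$ by $\varrho(\gamma x)/\varrho(x)$.

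Suppose that the topological manifold $\Delta/\Lambda$ is given the structure of a rough manifold $M$, which need not be related to its conformal structure. Denote by $d_M$ the lift to $\Delta$ of the path metric of $M$. The symbol $\asymp$ means equality up to bounded factors.

\begin{lemma}\label{L:transplant}
There is a distance function $d$ on $S^4$ such that
\begin{equation}\label{E:metric}
d(x,y)\; \asymp\;
\begin{cases}
\; \varrho(x)\, d_M(x,y) & \text{if $x, y \in \Delta$ and $d_M(x,y) \le 1$,}\\
\; |x - y| & \text{otherwise.}
\end{cases}
\end{equation}
Together with the smooth structure lifted from $M^\circ$, it makes $S^4$ into a rough sphere on which $\Lambda$ acts by bi-Lipschitz maps.
\end{lemma}

\begin{proof}
Approximate the identity $M \to \Delta/\Lambda$ by a Lipschitz map, lift it to $\Delta$, and extend it by the identity on $L$. Call the result $h$. Let $\delta$ be the path pseudometric with length element $\varrho\, ds_M$, in which $L$ is collapsed to a point. Then $\delta(x,L) \asymp \varrho(x)$ and $|hx - x| \le C\varrho(x)$. It follows that $d(x,y) = |hx - hy| + \delta(x,y)$ satisfies \eqref{E:metric}. All the remaining claims are consequences of \eqref{E:metric}, except for the existence of $\Phi$. To construct it we use the finiteness method of \cite{TV}.

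Choose a compact set $K \subset \Delta$ whose translates cover $\Delta$, a relatively compact open neighborhood $V$ of $K$, and a point $x_0 \in K$. For $\gamma \in \Lambda$ let $r_\gamma$ be the largest power of $2$ not exceeding $\varrho(\gamma x_0)$. The maps
\begin{equation}\label{E:boxes}
(x,t)\; \mapsto\; (\gamma x,\, r_\gamma (t + n)),\qquad \gamma \in \Lambda,\quad n \in \Z,
\end{equation}
carry $V \times (-1,2)$ to sets that we call boxes, and $K \times [0,1]$ to their cores. The cores cover $\Delta \times \R$. Two boxes that meet differ by one of finitely many transformations. We can therefore color the boxes with finitely many colors so that boxes of the same color are disjoint.

Begin with the identity map of $\Delta \times \R$, viewed as a map from the new Lipschitz structure to the standard one. Go through the colors in turn. In each box of the current color, make a change with compact support so that the map becomes locally bi-Lipschitz near the core, and remains so near the cores treated earlier. When this problem is written in the coordinates \eqref{E:boxes}, it takes only finitely many forms, by induction on the color. We use the same solution whenever the same form occurs, which keeps the induction going.

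The final homeomorphism moves each point across a bounded number of boxes, and hence by $O(\varrho)$. Extend it by the identity on $L \times \R$. For pairs of points a bounded number of boxes apart, it satisfies a uniform bi-Lipschitz estimate because there are finitely many local models. For all other pairs the estimate follows from \eqref{E:metric}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{A family of end-periodic manifolds}\label{S:periodic}

\subsection{The bundle of order two}\label{S:xi}
Let $\Top(4)$ be the group of homeomorphisms of $\R^4$. The space $\Top/O$ is $2$-connected with $\pi_3 = \Z/2$, and $\pi_3(\Top) = \Z \oplus \Z/2$; see \cite{KS}. By Quinn's theorem \cite[Theorem 8.7A]{FQ}, the map $\Top(4)/O(4) \to \Top/O$ is $5$-connected. It follows that $\pi_3(\Top(4)) \to \pi_3(\Top)$ is onto, with kernel generated by the tangent bundle of $S^4$.

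The element of order two in $\pi_3(\Top)$ has non-zero image in $\pi_3(\Top/O)$. Its stable spherical fibration is also non-trivial, because $\pi_4(G/\Top) = \Z$ injects into $\pi_3(\Top)$. That fibration is therefore $12 \in \Z/24$, which has $w_4 = 0$. Hence the element has a unique lift
\[
\kappa_0\, \in\, \pi_3(\Top(4))
\]
with Euler number zero, and $\kappa_0$ has order two. It is the clutching function of the bundle $\xi_0$.

The one-point compactification of $\xi_0$ is classified, up to fiber homotopy equivalence, by the only element of order two in $\pi_7(S^4) = \Z \oplus \Z/12$. The torsion subgroup here is the image of $\pi_3(SO(3))$. Let $\zeta$ be the $5$-plane bundle over $S^4$ obtained by stabilizing six times the generator of $\pi_3(SO(3))$, and use the same letter for its pull-backs. For the bundle $\E$ of Theorem \ref{T:family} we then have a fiber homotopy equivalence
\begin{equation}\label{E:zeta}
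g: \E \to S(\zeta),\qquad\text{where}\quad p_1(\zeta)[B] = \pm 24.
\end{equation}
We take $g$ to be tame. The Thom class $\tau \in H^4(\E;\Z)$, which vanishes on the section at infinity, satisfies $\tau^2 = 0$.

\subsection{The construction}
Let $\HH \subset \R^4 \subset S^4$ be the open ball of radius $1/2$, and write $X = \HH/\Gamma$ with $\Gamma$ a group of M\"obius transformations. The quotient of $S^4 - \p\HH$ by $\Gamma$ consists of two copies of $X$. Give the inner copy the smooth structure of $X'$, and the outer copy the standard one. Lemma \ref{L:transplant} produces a rough sphere $\Sigma$ with an action of $\Gamma$.

Let $Y \subset X'$ be a connected oriented smooth hypersurface, and $\tilde Y \subset \HH$ its preimage. The bundle $TX'|_Y$ is trivial. A trivialization and the exponential map of $X'$ give a smooth equivariant family of orientation preserving smooth embeddings of the unit ball,
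\[
e_y: D^4 \to \HH \subset \Sigma^\circ,\qquad e_y(0) = y \in \tilde Y.
\]
Since Stiefel--Whitney classes are topological invariants, $f^*TX|_Y$ is trivial as well. Approximating $f|_Y$ by a smooth map, we obtain a smooth equivariant map from $\tilde Y$ to the oriented frame bundle of hyperbolic space. We view it as a family $g_y$ of M\"obius transformations preserving $\HH$, with $g_y(0)$ close to $y$. Put
\[
W_y\; =\; g_y(D^4) - e_y(\operatorname{int} D^4)\; \subset\; \Sigma.
\]
The two boundary spheres of $W_y$ lie smoothly in $\Sigma^\circ$, on opposite sides of $\p\HH$. Identifying $g_y(x)$ with $e_y(x)$ for $x \in S^3$ gives a rough manifold $F_y$, which depends only on the image of $y$ in $Y$. By the annulus theorem \cite{FQ}, it is homeomorphic to $S^1 \times S^3$. Its infinite cyclic cover
\[
\tilde F_y\; =\; \ldots\, \cup\, W_{y,-1}\, \cup\, W_{y,0}\, \cup\, W_{y,1}\, \cup\, \ldots
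\]
has two periodic ends. We number the segments from the outside in, and denote by $t$ the covering translation taking $W_{y,n}$ to $W_{y,n+1}$. A second application of Lemma \ref{L:transplant}, with $\Lambda$ generated by $x \mapsto x/2$, makes $\tilde F_y \cup \{0,\infty\}$ into a rough sphere.

Isotopy extension in $\Sigma^\circ$ shows that the $W_y$, and hence the $F_y$, form a bundle over $Y$. Near the singular set its transition maps are elements of $\Gamma$, locally independent of $y$. Elsewhere they are smooth in all variables. By \eqref{E:metric}, their lifts to $\tilde F_y \cup \{0,\infty\}$ are uniformly bi-Lipschitz. Taking the fiberwise mapping torus of $t$, we get a bundle
\[
\E_Y \to Y \times S^1.
\]
To obtain admissible metrics, choose them on the $F_y$ using a partition of unity on $Y$, multiply their lifts by $4^{-|n|}$ on the $n$-th segment, and use a partition of unity on $S^1$. Thus $\E_Y$ is a bundle of rough spheres.

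\subsection{The topological type}
By Kister's theorem \cite{kister}, $\Top(4)$ is homotopy equivalent to the space of embeddings of an open $4$-ball into itself. The embeddings $\kappa_y = g_y^{-1} e_y$ therefore define a homotopy class $\kappa: Y \to \Top(4)$. It expresses the germ of $f$ at $y$ in smooth coordinates on $X'$ and on $X$. Its image in $[Y,\Top/O] = H^3(Y;\Z/2)$ is thus the restriction of $\cs(f)$.

\begin{lemma}
The bundle $\E_Y$ is the fiberwise one-point compactification of the $\R^4$-bundle over $Y \times S^1$ with clutching function $\kappa$.
\end{lemma}

\begin{proof}
The sets $D_y = W_{y,0} \cup W_{y,1} \cup \ldots \cup \{0\}$ form a bundle of $4$-balls over $Y$, whose boundary is trivialized by $g_y^{-1}$. By the Alexander trick, this extends to a trivialization $\theta_y: D_y \to D^4$, unique up to isotopy. So $\E_Y - \infty$ is trivial over $Y$, and its clutching function is the family of embeddings $\theta_y\, t\, \theta_y^{-1}$. A second extension $\theta'_y$ is given by $g_y^{-1}$ on $W_{y,0}$ and by $\kappa_y \theta_y t^{-1}$ on $tD_y$. The clutching function is therefore homotopic to $\theta'_y\, t\, \theta_y^{-1} = \kappa_y$.
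\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}, assuming Theorem \ref{T:family}]
The group $H_3(X';\Z)$ is generated by connected oriented smooth hypersurfaces. Suppose that $\cs(f)$ is not zero on one of them, $Y$. Then $\kappa$ has the same image in $[Y,\Top(4)/O(4)]$ as the composition of $\kappa_0$ with a map $Y \to S^3$ of degree one. The two differ by a map $Y \to SO(4)$, which we remove by changing the trivialization of $TX'|_Y$. Now $\E_Y$ contradicts Theorem \ref{T:family} with $B = Y \times S^1$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The deformation complex}\label{S:complex}
In this section $\Sigma$ is a rough sphere with an admissible metric. Apart from those involving a connection, all constants depend only on the bi-Lipschitz constants in the definitions.

\subsection{The Poincar\'e lemma}
A form on $\Sigma$ is a measurable form on $\Sigma^\circ$. We write $d\alpha = \beta$ if this holds weakly for the pull-backs to the Lipschitz manifold $\Sigma \times \R$. The Leibniz rule and Stokes' theorem are inherited from $\Sigma \times \R$.

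Small balls $B(x,r) \subset \Sigma$ have volume comparable to $r^4$. The Riesz potential
\[
Iv\,(x) = \int_\Sigma\, \frac{v(y)}{d(x,y)^3}\; dy
\]
therefore maps $L^s$ to $L^{s^*}$, where $1 < s < 4$ and $1/s^* = 1/s - 1/4$. An integral operator whose kernel is dominated by that of $I$ is compact from $L^s$ to $L^{s'}$ whenever $1 < s, s' < \infty$ and $1/s' > 1/s - 1/4$.

\begin{lemma}\label{L:poincare}
There is an operator $T$ of degree $-1$ on forms such that
\[
dT + Td = 1 - \Pi,
\]
where $\Pi$ projects functions onto constants, has rank one on $4$-forms, and is zero in other degrees. The operator $dT$ is bounded on $L^s$ for $1 < s < \infty$, and for Lipschitz functions $\varphi$,
\[
|T\alpha| \le C\, I|\alpha|\qquad\text{and}\qquad |\,[dT,\varphi]\,\alpha| \le C \operatorname{Lip}(\varphi)\, I|\alpha|.
\]
For small $r$ there are local operators with the same properties, taking forms on $B(x,cr)$ to forms on $B(x,r)$, for which $\Pi$ vanishes in all positive degrees.
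\end{lemma}

\begin{proof}
Let $P \subset S^4 \times \R$ be a compact cylinder containing $\Phi(\Sigma \times [-1,1])$. In the local case, let $P$ be a coordinate ball of radius comparable to $r$ containing $\Phi(B(x,r) \times [-r,r])$. Put $T_P = d^*G$, where $G$ is Green's operator on $P$ with absolute boundary conditions. Then $dT_P + T_P\, d$ is the identity minus the harmonic projection, and the kernel of $T_P$ is $O(|z - z'|^{-4})$. Moreover, $dT_P$ is a singular integral operator, bounded on $L^s$, whose kernel is $O(|z - z'|^{-5})$.

To define $T\alpha$, pull $\alpha$ back to $P$, apply $T_P$, and average the restrictions to the slices $\Sigma \times \{t\}$ against a bump function of $t$. Averaging commutes with $d$ and is left inverse to pulling back. The estimates hold because
\begin{equation}\label{E:kernel}
\int_\R\, (d(x,y) + |t|)^{-4}\, dt\; \le\; C\, d(x,y)^{-3}.\qedhere
\end{equation}
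\end{proof}

On $2$-forms, $dT$ is a projection onto the space $Z^s$ of closed forms in $L^s$, and all of these are exact. So $Z^2$ is its own annihilator for the wedge product. This implies that the self-dual projection $\pi^+: Z^2 \to L^2(\Lambda^+)$ is an isomorphism which scales norms by $1/\sqrt 2$. The spaces $Z^s$ form an interpolation scale, and invertibility is an open condition along such a scale \cite{shneiberg}. Hence $\pi^+: Z^s \to L^s(\Lambda^+)$ is invertible for $2 \le s \le p_1$, for some $p_1 \in (2,4)$. The operator $Q = T\,(\pi^+|_{Z^s})^{-1}$ satisfies
\[
d^+Q = 1\qquad\text{and}\qquad dT + Q\,d^+ = 1\quad\text{on $1$-forms}.
\]

\subsection{Fredholm theory}
Fix $p \in (2,p_1)$, put $q = p^*$, and fix $q' \in (4,q)$. Following \cite{DS}, we use the Banach spaces
\[
\Omega^0 = \{\phi \in L^q \mid d\phi \in L^q\},\qquad
\Omega^1 = \{a \in L^q \mid da \in L^p\},\qquad
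\Omega^+ = L^p(\Lambda^+).
\]
By Lemma \ref{L:poincare}, $\Omega^0$ is an algebra of H\"older continuous functions. Bundles will have transition functions in $\Omega^0$, and connections will have local forms in $\Omega^1$. Gauge transformations form a Banach Lie group which acts smoothly on connections, and curvature is a smooth map to $L^p$. The Chern--Weil formula for $c_2$ holds for connections pulled back by a Lipschitz map to $S^4$, and hence for all connections by Stokes' theorem.

Let $E$ be a vector bundle with a connection $A$. Choose local trivializations, in which $A$ has forms $a_i$, and subordinate Lipschitz functions with $\sum \varphi_i^2 = 1$. Put $T_E = \sum \varphi_i T \varphi_i$ and $Q_E = \sum \varphi_i Q \varphi_i$.

\begin{lemma}\label{L:fredholm}
The operator $D_A = (T_E, d_A^+): \Omega^1(E) \to \Omega^0(E) \oplus \Omega^+(E)$ is Fredholm, and $T_E\, d_A - 1$ is compact on $\Omega^0(E)$. Moreover,
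\begin{equation}\label{E:elliptic}
\|b\|_{\Omega^1}\; \le\; C\,(\,\|D_A b\| + \|b\|_{L^{q'}}).
\end{equation}
\end{lemma}

\begin{proof}
Applying $dT + Qd^+ = 1$ to each $\varphi_i b$ gives
\begin{equation}\label{E:parametrix}
b\; =\; d_A T_E\, b + Q_E\, d_A^+ b - Rb,
\end{equation}
where
\[
Rb\; =\; \sum_i\; (\varphi_i a_i + d\varphi_i)\, T(\varphi_i b) + \varphi_i\, Q\,\pi^+\big((\varphi_i a_i - d\varphi_i) \wedge b\big).
\]
Since $1/q + 1/q' < 1/p$, the operator $R$ is bounded from $L^{q'}$ to $\Omega^1$. This proves \eqref{E:elliptic}. It is also compact on $L^{q'}$, so $R^2$ is compact on $\Omega^1$. Similar calculations show that $T_E\, d_A - 1$, $\,d_A^+ Q_E - 1$ and $d_A^+ d_A$ are compact. Thus both composites of $D_A$ with $(d_A,Q_E)$ are unipotent modulo compact operators.
\end{proof}

Now let $E$ be a vector bundle over the total space of a bundle of rough spheres. The transition maps of $\E$ act on our Banach spaces, and the action is strongly continuous in $b$. Patching the above operators by a partition of unity on $B$, we obtain strongly continuous families whose compact error terms are norm continuous. Hence there is an index class
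\[
\ind E\; =\; [\ker D_A] - [\operatorname{coker} D_A]
\]
in $K(B)$, or in $KO(B)$ if $E$ is real. It is the index of the deformation complex $\Omega^0(E) \to \Omega^1(E) \to \Omega^+(E)$. It does not depend on the choices, because connections form a convex set and so do left parametrices of $d_A$. It is additive in $E$, commutes with base change, and is linear over vector bundles on $B$. The trivial line bundle has index $-1$.

If $E$ is the image of a tame projection and $A$ is the induced connection, then $a_i$ and $da_i$ are bounded. In that case Lemma \ref{L:fredholm} also holds with $p = q = q' = 2$. The index is the same, since all the error terms improve integrability. We write $\Omega^0_2$ and $\Omega^1_2$ for the resulting Hilbert spaces.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{An index theorem for rough spheres}\label{S:index}

\begin{theorem}\label{T:index}
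Let $\E \to B$ be a bundle of rough spheres, and $\psi: \E \to S^4$ a continuous map which is an orientation preserving homeomorphism on each fiber. Let $E$ be a complex vector bundle on $S^4$. Then, modulo torsion, $\ind \psi^*E$ is the trivial bundle whose rank is the index of $E$ on the round sphere.
\end{theorem}

We will use $\psi$ to cancel the de Rham complex of the fiber against that of the round sphere. The cancellation is by operators of arbitrarily small propagation, but we have no control over their norms. We begin with a vanishing result that requires no such control.

\subsection{Involutions of small propagation}
Let $M$ be a closed manifold. Let $\cH$ be a countably generated Hilbert $C(B)$-module with a grading $\gamma$, on which $C^\infty(M)$ acts by even adjointable operators. The word compact will be understood in the sense of Hilbert modules. By a \emph{cycle on $M$} we mean an adjointable operator $J$ on $\cH$, with $J^2 = 1$, of one of two kinds:
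\begin{enumerate}
\item[(S)] the action preserves adjoints, $\gamma J$ is skew-adjoint, and $[J,\varphi]$ is compact for all $\varphi \in C^\infty(M)$;
\item[(E)] $J$ is odd, and $[[J,\varphi],\varphi']$ and $[J,\varphi]\,[J,\varphi']$ are compact for all $\varphi, \varphi' \in C^\infty(M)$.
\end{enumerate}
In both cases the component $J_{-+}: \cH_+ \to \cH_-$ is invertible. This is clear in case (E). In case (S) we have
\begin{equation}\label{E:blocks}
J = \begin{pmatrix} a & b^* \\ b & c \end{pmatrix}
\end{equation}
with $a$ and $c$ skew-adjoint, so that $b^*b = 1 + a^*a$ and $bb^* = 1 + c^*c$.

If a vector bundle $E$ on $M$ is the image of a smooth $n \times n$ projection $P$, then $PJ_{-+}P: P\cH_+^n \to P\cH_-^n$ is Fredholm. We denote its index by $\langle J,E\rangle \in K(B)$. It vanishes for trivial bundles.

The following remark will be used twice. Suppose that $PJP$ is changed by a matrix $z$ whose entries are sums of terms $\varphi\,[J,\varphi']$, and that the result is still an involution modulo compact operators. Then the index does not change. Indeed, $z$ is compact in case (S). In case (E), $z^2$ is compact, so the straight path between the two operators consists of involutions modulo compact operators.

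We say that $J$ has propagation at most $\eta$ if $\varphi J \varphi' = 0$ whenever the supports of $\varphi$ and $\varphi'$ are more than $\eta$ apart.

\begin{proposition}\label{P:torus}
There is an $\eta > 0$ such that $\langle J,E\rangle$ is torsion for every cycle $J$ on $S^4$ of propagation at most $\eta$ and every $E$.
\end{proposition}

\begin{proof}
Let $\T$ be the flat $4$-torus and $j: \T - \{0\} \to S^4$ an immersion. Fix a small $r > 0$ and write $B_k \subset \T$ for the ball of radius $kr$ about $0$. Choose $\rho$ much smaller than $r$, so that $j$ embeds each ball of radius $100\rho$ centered outside $B_1$. Choose points $x_1,\ldots,x_m \notin B_1$ and functions $\varphi_i$ supported in $B(x_i,\rho)$, with $\sum \varphi_i^2 = 1$ outside $B_2$. Use $j$ to regard each $\varphi_i$ as a function on $S^4$. We take $\eta$ small compared with all these data.

\smallskip\noindent
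\emph{Pulling back to the punctured torus.} Choose smooth maps $S^4 \to B(x_i,3\rho)$ which invert $j$ on $B(x_i,2\rho)$. Through the $i$-th map, $C^\infty(\T)$ acts on the $i$-th summand of $\cH^m$. Define operators $J'$ and $e$ on $\cH^m$ by
\[
J'_{ik} = \varphi_i J \varphi_k,\qquad e_{ik} = \varphi_i \varphi_k\qquad\text{if}\quad d(x_i,x_k) \le 10\rho,
\]
all other entries being zero. Then $e$ commutes with functions. Call a matrix an \emph{end matrix} if its $(i,k)$ entry vanishes unless $x_i$ and $x_k$ both lie in $B_3$. Modulo end matrices,
\[
J'^{\,2} = e,\qquad e^2 = e,\qquad eJ' = J'e = J'.
\]
In fact $Z = J'^{\,3} - J'$, $\,ZJ'$ and $ZJ'^{\,2}$ are all end matrices.

\smallskip\noindent
\emph{Filling in the puncture.} On $\cH^m \oplus \cH^m$, graded by $\gamma \oplus (-\gamma)$, consider
\[
\hat J\; =\; \begin{pmatrix} \sin(\pi J'/2) & \cos(\pi J'/2) \\ \cos(\pi J'/2) & -\sin(\pi J'/2) \end{pmatrix}.
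\]
This is an involution. It is odd in case (E), and its product with the grading is skew-adjoint in case (S). If $h$ is an entire function vanishing at $0$ and $\pm 1$, then $h(J') = Z\,h_1(J') + Z\,h_2(J')\,Z$, with $h_1$ a quadratic polynomial and $h_2$ entire. So $h(J')$ is an end matrix. Consequently
\[
\hat J\; =\; \begin{pmatrix} J' & 1 - e \\ 1 - e & -J' \end{pmatrix}\qquad\text{modulo end matrices}.
\]
Let a function $\varphi$ which is constant on $B_4$ act on the first copy of $\cH^m$ as before, and on the second copy by
\[
\varphi(0) + (\varphi - \varphi(0))\,(1 - e).
\]
End matrices are annihilated on both sides by $\varphi - \varphi(0)$. It follows that this is an action, that $\hat J$ has propagation at most $10r$, and that $[\hat J,\varphi] = [J',\varphi] \oplus 0$. Every bundle on $\T$ is the image of a projection which is constant on $B_4$, so we may treat $\hat J$ as a cycle on $\T$.

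\smallskip\noindent
\emph{Twisting by flat bundles.} Choose functions $\theta_a$ on $\T$, constant on $B_4$ and supported in small balls, with $\sum \theta_a^2 = 1$. A point $\chi$ of the dual torus $\T^*$ gives a flat unitary line bundle, with transition constants $\chi_{ab}$ between nearby balls. This bundle is the image of $P_\chi = (\chi_{ab}\,\theta_a \theta_b)$. The matrix
\[
\hat J_\chi\; =\; (\chi_{ab}\, \theta_a\, \hat J\, \theta_b)
\]
acts on the image of $P_\chi$, and $\hat J_\chi^2 = P_\chi$ by the cocycle identity. It has the same symmetry as $\hat J$, so its component $(\hat J_\chi)_{-+}$ is invertible. It differs from $P_\chi \hat J P_\chi$ by the matrix with entries $\sum_c \chi_{ab}\,\theta_a \theta_c\, [\hat J,\theta_c]\, \theta_b$. By the remark above, the index of $\hat J$ twisted by the Poincar\'e line bundle is zero in $K(B \times \T^*)$.

The twisted index $K^*(\T \times M) \to K^*(B \times M)$ is natural in the parameter manifold $M$ and linear over $K^*(M)$. Rationally it is therefore the slant product with a fixed class in $H_*(\T) \otimes H^*(B)$. The K\"unneth components of the Chern character of the Poincar\'e bundle span $H^*(\T;\Q)$, so that class is zero. Thus $\langle \hat J,E\rangle$ is torsion for every bundle $E$ on $\T$.

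\smallskip\noindent
\emph{Excision.} Let $V \subset \T$ be a ball of radius $\rho$ far from $B_4$. A bundle $E$ on $S^4$ is the image of a projection $P$ which equals a constant $P_0$ outside $j(V)$. We may regard $P$ as a projection on $\T$ as well. Near $V$, the cycle $\hat J$ is the direct sum of a copy of $J$, acting on $e\cH^m$, and an involution commuting with all functions. Rotate this copy of $J$ into the original one, through an angle equal to $\pi/2$ on $V$ and zero outside a slightly larger ball. This carries $P \oplus P_0$ to $P_0 \oplus P$ on the two copies, and changes the operator by terms $\varphi\,[J,\varphi']$. Hence $\langle J,E\rangle = \langle \hat J,E\rangle$.
\end{proof}

\subsection{Proof of Theorem \ref{T:index}}
We use complex forms. Duals and transposes are taken with respect to the pairing $\int \alpha \wedge \bar\beta$. On each fiber of $\E$ there is a self-dual complex of Hilbert spaces
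\[
\K_\Sigma:\qquad \Omega^0_2\; \to\; \Omega^1_2\; \to\; L^2(\Lambda^2)\; \to\; (\Omega^1_2)^*\; \to\; (\Omega^0_2)^*.
\]
The operators of Lemma \ref{L:poincare} act on $\K_\Sigma$, because $dT$ and $Td$ are bounded on $L^2$. By the same lemma they commute with Lipschitz functions modulo compact operators.

The commutator $[d,\varphi] = d\varphi\,\wedge$ need not be compact on $\K_\Sigma$. However, multiplication by $\omega = d\varphi \wedge d\varphi'$ is compact. On $\Omega^0_2$ this holds because $\Omega^0_2 \to L^2$ is compact, and on $L^2(\Lambda^2)$ it follows by duality. On $\Omega^1_2$ it follows from $\omega \wedge a = d(\omega\, Ta) + \omega \wedge Tda$.

The continuous sections of $\K_\Sigma$ over $B$ form a Hilbert module. All the operators below are strongly continuous in $b$ together with their adjoints, and the compact ones are norm continuous.

\smallskip
Choose a tame map $\psi_\ep: \E \to S^4$ within $\ep$ of $\psi$, and let functions on $S^4$ act on $\K_\Sigma$ through it. Let $S$ be the smoothing operator on forms on $S^4$ given by averaging over rotations of size less than $\ep$, with respect to a smooth symmetric probability measure. Then $w = \psi_\ep^*\, S$ is a compact chain map. Since $\psi_\ep$ has degree one on the fibers, $w^t w = S^2$. Call a family of operators depending on $\ep$ \emph{controlled} if its propagation tends to zero with $\ep$.

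\begin{lemma}\label{L:homotopy}
There is a controlled operator $h$ on $\K_\Sigma$ with $dh + hd = 1 - ww^t$. It commutes with functions modulo compact operators, and it is compact as an operator on $L^2$ forms.
\end{lemma}

\begin{proof}
The conditions are convex, so we may work in one local trivialization of $\E$. The chain map $v_0 = 1 - ww^t$ annihilates constants. It is controlled with respect to the metric of $\Sigma$, because $\psi$ is a homeomorphism on the fibers. Given $v_k$, choose a fine Lipschitz partition of unity $\chi_i$. Let $T_i$ be the local operator of Lemma \ref{L:poincare} for a ball containing all points within the propagation of $v_k$ from the support of $\chi_i$. Put
\[
h_k = \sum_i \chi_i\, v_k\, T_i\qquad\text{and}\qquad v_{k+1} = -\sum_i d\chi_i \wedge v_k\, T_i.
\]
Then $dh_k + h_k d = v_k - v_{k+1}$. By induction, $v_{k+1}$ is a controlled chain map, compact on $L^2$, which annihilates forms of degree at most $k$. So $v_5 = 0$, and $h = h_0 + \ldots + h_4$ is the required homotopy. On $\K_\Sigma$ it agrees with $\sum \chi_i T_i$ modulo compact operators.
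\end{proof}

Let $\K_0$ be the de Rham complex of the round sphere. The same construction gives a controlled pseudodifferential homotopy between $1$ and $S^2$ on $\K_0$. Now let $\K$ be the total complex of
\begin{equation}\label{E:cone}
\K_0\; \xrightarrow{\;(w,\,S)\;}\; \K_\Sigma \oplus \K_0\; \xrightarrow{\;(w^t,\,-S)\;}\; \K_0,
\end{equation}
with the columns placed in degrees $-1$, $0$ and $1$. The composite of the two arrows is $w^tw - S^2 = 0$. In the copies of $\K_0$, we complete the forms of total degree $k$ in the Sobolev norm of order $2 - k$.

Give the middle column the difference of the two wedge pairings, and pair the outer columns with each other. The two arrows are then transposes of each other, so with the usual signs $\K$ is a self-dual complex. The pairing on $\K^2$ is defined pointwise, and the Hodge stars split $\K^2$ into definite parts $\K^2_\pm$.

We claim that $\K$ has a controlled contraction. Write $d$ for the differential of the columns and $\delta$ for the arrows in \eqref{E:cone}. Define chain maps $m$ in the opposite direction by
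\[
x \mapsto \tfrac 12\,(wx,-Sx)\qquad\text{and}\qquad (y,z) \mapsto \tfrac 12\,(w^ty + Sz).
\]
Then $\delta m + m\delta$ is diagonal, with entries $S^2$, $ww^t$, $S^2$, $S^2$. Let $h$ be the direct sum of the homotopies found above, and put $\p = d + \delta$. We have
\[
\p\,(h + m) + (h + m)\,\p\; =\; 1 + n,\qquad n = \delta h + h\delta.
\]
The operator $n$ commutes with $\p$ and moves each column to the next, so $n^3 = 0$. Hence $H = (h + m)(1 - n + n^2)$ is a controlled contraction. Average it with its transpose, and then replace $H$ by $H\p H$. We obtain a controlled self-dual contraction with $H^2 = 0$. It still commutes with functions modulo compact operators, since $H\,[\p,\varphi]\,H$ is compact.

It follows that
\[
J_E = \p + H\quad\text{on $\K$}\qquad\text{and}\qquad J_S = \p H - H\p\quad\text{on $\K^2_+ \oplus \K^2_-$}
\]
are controlled cycles on $S^4$, of kinds (E) and (S) respectively. By Proposition \ref{P:torus}, both $\langle J_E,E\rangle$ and $\langle J_S,E\rangle$ are torsion once $\ep$ is small.

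Finally, compress $\K$ by a projection with image $E$. The result is an exact complex modulo compact operators. Such complexes have an index, which is additive in short exact sequences and unchanged by compact perturbations. Let $a_\pm \in K(B)$ be the indices of the compressions of the quotient complexes
\[
\K^{-1} \to \K^0 \to \K^1 \to \K^2_\pm.
\]
Since $\delta$ is compact, each of these is a compact perturbation of the direct sum of a deformation complex on $\Sigma$ and a fixed elliptic complex on the round sphere. In particular,
\begin{equation}\label{E:aplus}
a_+\; =\; \ind \psi^*E + k,
\end{equation}
where $k$ is an integer independent of $\E$.

The kernel of the map from $\K$ to the first quotient complex is the dual of the second. Therefore $a_+ + a_- = \pm \langle J_E,E\rangle$. Next, $J_S\,\p = \p$ on $\K^1$. In the notation of \eqref{E:blocks} this gives
\[
b\,\pi^+\p\; =\; (1 - c)\,\pi^-\p.
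\]
Compressions of $1 - c$ are invertible because $c$ is skew-adjoint. Therefore $a_- - a_+ = \langle J_S,E\rangle$. We conclude that $a_+$ is torsion. The theorem follows by comparing \eqref{E:aplus} with the same formula for the round sphere. \qed

\subsection{Two consequences}
Suppose now that the bundle $\E$ of Theorem \ref{T:family} is a bundle of rough spheres. Write $\E_N$ for its pull-back to a space $N$ over $B$. Let $E_0$ be the $SU(2)$ bundle on $S^4$ with $c_2 = 1$. Its index on the round sphere is zero.

\begin{corollary}\label{C:chern}
Let $N$ be a closed manifold over $B$, and let $E$ be a complex bundle on $\E_N$ with $\ch E = x + y\,\tau$, where $x, y \in H^*(N;\Q)$. Then $\ch(\ind E) = -x - 2y$.
\end{corollary}

\begin{proof}
By linearity over $K(N)$, it suffices to check this on $\E$ for the trivial bundle and for the rational class with Chern character $\tau$. The first case is known. For the second, pull back by the map $B \,\#\, B \to B$ of degree two, which is injective on rational cohomology. Since $\xi_0$ has order two, $\E$ becomes topologically trivial, and the class becomes $\psi^*(2 - E_0)$. Its index is $-2$ by Theorem \ref{T:index}.
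\end{proof}

\begin{lemma}\label{L:spin}
Let $N$ be a connected $2$-complex over $B$, and $E$ a real vector bundle on $\E_N$ which is trivial on the section at infinity. Then $w_1$ and $w_2$ of $\ind E$ vanish.
\end{lemma}

\begin{proof}
Topologically, $\E_N = N \times S^4$. The reduced class of $E$ lies in $KO^{-4}(N) = \Z$, which is generated by the reduced class of the real bundle underlying $E_0$. So $E$ is stably a combination of $E_0$ and trivial bundles. The index of $E_0$ is a quaternionic virtual bundle, and that of a trivial bundle is trivial.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Proof of Theorem \ref{T:family}}\label{S:proof}
We assume that $\E$ is a bundle of rough spheres and derive a contradiction.

\subsection{Balanced instantons}
Let $A$ be an $SU(n)$ connection with $c_2 = 1$ on the fiber $\Sigma_b$. Using the map $g$ of \eqref{E:zeta}, define its center of mass by
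\[
m(A)\; =\; \frac 1{8\pi^2} \int_{\Sigma_b} g \cdot \tr(F_A \wedge F_A)\; \in\; \zeta_b.
\]
We call $A$ a \emph{balanced instanton} if $F_A^+ = 0$ and $m(A) = 0$. The next two results are proved in Section \ref{S:estimates}.

\begin{proposition}\label{P:compact}
For any bundle of rough spheres over a compact base, and any tame map $g$ to a unit sphere bundle, the space of gauge equivalence classes of balanced instantons is compact.
\end{proposition}

On a single fiber, every $SU(2)$ connection with $c_2 = 1$ is irreducible. By Theorem \ref{T:index} its deformation complex has index $5$. Hence $(F^+,m)$ is a Fredholm section of index zero with compact zero set, and its zeros can be counted modulo two.

\begin{proposition}\label{P:degree}
This count is odd.
\end{proposition}

\subsection{A finite dimensional model}
Let $\cC \to B$ be the space of isomorphism classes of $SU(3)$ connections with $c_2 = 1$ on the fibers of $\E$, framed at infinity. By Lemma \ref{L:fredholm} the operators $d_A$ have closed complemented range. So the usual slice construction makes the fibers of $\cC$ into Banach manifolds. There is a universal bundle $\EE$ on $\E_{\cC}$, and $SU(3)$ acts by changing the framing.

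Line bundles on $S^4$ are trivial. A reducible connection is therefore the sum of a line bundle and an irreducible connection of rank two. So each stabilizer in $\cC$ is either the center, or is conjugate to the circle
\[
H\; =\; \{\,\operatorname{diag}(z,z,z^{-2})\,\}.
\]

The equivariant section $s = (F^+,m)$ is Fredholm along the fibers, with index class $\ind(\ad \EE) + \mathfrak{su}(3) - \zeta$ of rank $4 + 8 - 5 = 7$. Its zero set $Z$ is compact.

\begin{lemma}\label{L:model}
There exist a representation $V'$ of $SU(3)$, an invariant open set $U \subset B \times V'$, an equivariant map $U \to \cC$ over $B$, and an equivariant vector bundle $\cO \to U$ with an equivariant section $\sigma$, such that $(U,\cO,\sigma)$ is a finite dimensional reduction of $s$ with zero set $Z$. Equivariantly,
\begin{equation}\label{E:tangent}
TU - \cO\; =\; TB + \ind(\ad \EE) + \mathfrak{su}(3) - \zeta.
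\end{equation}
\end{lemma}

\begin{proof}
By compactness there is a finite dimensional representation $V$, with an equivariant bundle map from $V$ to the target of $s$, whose image spans the cokernel of the fiberwise derivative at every point of $Z$. It is built near finitely many orbits and extended using cut-off functions. These can be taken $C^1$ along the fibers because the norms of $L^p$ and $L^q$ are $C^1$.

In a local trivialization of $\E$, the section $s$ and its derivative are norm continuous in $b$. The stabilizing term and its derivative are strongly continuous in $b$, and its derivative in $A$ is $O(|v|)$. So the implicit function theorem with parameters applies to the equation $s(A) + v = 0$ near $Z \times \{0\}$. Its solutions form a continuous family over $B$ of finite dimensional $C^1$ manifolds.

Embed a neighborhood of $Z$ in this family fiberwise and equivariantly into some $B \times V'$. Let $U$ be a fiberwise tubular neighborhood, with normal bundle $\nu$. Take $\cO = V \oplus \nu$, and let $\sigma$ be the sum of $v$ and the tautological section of $\nu$.
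\end{proof}

The point of the last step is that $U$ is a \emph{smooth} manifold. We make $\cO$ and $\sigma$ smooth, keeping the zero set compact. By Lemma \ref{L:spin} and \eqref{E:tangent}, $\cO$ is orientable.

The centralizer of $H$ acts on the fixed set $U^H$ through a free action of $SO(3)$. On the quotient, perturb the section $\sigma^H$ of $\cO^H$ to be transverse to zero, and let $N$ be its zero set. This is a closed smooth manifold over $B$. The rank two summands of the reducible connections define an $SO(3)$ bundle $\mathfrak g$ on $\E_N$. The fixed part of \eqref{E:tangent} gives
\begin{equation}\label{E:TN}
TN\; =\; TB + \ind \mathfrak g - \zeta,
\end{equation}
so $N$ has dimension four.

Over a regular value $b \in B$, the points of $N$ count the balanced $U(2)$ instantons on $\Sigma_b$. The trace part of the anti-self-duality equation is linear, and by Lemma \ref{L:poincare} it has a unique and regular solution up to gauge. Proposition \ref{P:degree} therefore shows that $N \to B$ has odd degree.

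\begin{lemma}
The bundle $\mathfrak g$ is the adjoint bundle of an $SU(2)$ bundle $E$ on $\E_N$, and $N$ is spin.
\end{lemma}

\begin{proof}
The first statement is an observation of Akbulut, Mrowka and Ruan \cite{AMR}. The class $w_2(\mathfrak g)$ is pulled back from $N$, so it can be tested on closed surfaces $F \to N$. Over $\E_F = F \times S^4$, lift $\mathfrak g$ to a $U(2)$ bundle. Its class $c_2$ is the generator of $H^4(S^4)$. The Wu formula $Sq^2 c_2 = c_1c_2$ then shows that $c_1$ is even. Hence $w_2(\mathfrak g) = 0$. The second statement now follows from Lemma \ref{L:spin} and \eqref{E:TN}.
\end{proof}

Write $c_2(E) = \tau + u$ with $u \in H^4(N;\Z)$. Since $\tau^2 = 0$,
\begin{equation}\label{E:chE}
\ch E\; =\; 2 - c_2 + \frac{c_2^2}{12}\; =\; (2 - u) + \Big(\frac u6 - 1\Big)\,\tau.
\end{equation}
Corollary \ref{C:chern} gives
\begin{equation}\label{E:chV}
\ch(\ind E)\; =\; \frac 23\, u.
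\end{equation}

\subsection{The first calculation}

\begin{proposition}\label{P:zero}
For some orientation of $N$, we have $u[N] = 0$.
\end{proposition}

\begin{proof}
Integrating the equivariant class $c_3(\EE)$ over the fibers gives a class in $H^2_{SU(3)}(U;\Z)$. Every such class is the first Chern class of an equivariant line bundle \cite{HY}; call it $\cL$. At a point of $U^H$ the class $c_3$ equals $-2x\,(c_2 + x^2)$, where $x$ generates $H^2(BH)$. So $H$ acts on $\cL$ with weight $-2$.

It follows that $SU(3)$ acts on the unit circle bundle $S(\cL)$ with finite stabilizers. The quotient $U' = S(\cL)/SU(3)$ is an oriented orbifold, on which the circle acts by scalar multiplication in $\cL$. The bundle $\cO$ descends to $U'$, and
\[
\dim U' - \operatorname{rank} \cO\; =\; 4 + 7 + 1 - 8\; =\; 4.
\]
The section $\sigma$ defines an equivariant Euler class $e(\cO,\sigma)$ with compact support. Its degree is less than $\dim U'$, so its integral over $U'$ is zero.

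We evaluate the same integral by the localization formula \cite{AB}. The fixed set of the circle is $U^H/SO(3)$, with orbifold group $\Z/2$ at every point. The fixed part of $e(\cO,\sigma)$ is dual to $N$, with the orientation induced by those of $U'$ and $\cO$. The moving part of $TU' - \cO$ comes from the off-diagonal part of $\ad \EE$ in \eqref{E:tangent}. It equals $\ind E \otimes \ell$, where $\ell$ is an orbifold line bundle on which the circle acts with a fixed non-zero weight.

By \eqref{E:chV}, $\ind E$ has rank zero and its rational first Chern class vanishes. If $y$ denotes the equivariant first Chern class of $\ell$, which is invertible after localization, we obtain
\[
0\; =\; \int_N \frac 1{e(\ind E \otimes \ell)}\; =\; \int_N \Big(1 + \frac{\ch_2(\ind E)}{y^2}\Big).
\]
The right hand side is a non-zero multiple of $u[N]$.
\end{proof}

\subsection{The second calculation}

\begin{proposition}\label{P:six}
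For any orientation of $N$, we have $u[N] \equiv 6 \pmod{12}$.
\end{proposition}

\begin{proof}
Use the fiber homotopy equivalence \eqref{E:zeta} to move $E$ to the total space of $S(\zeta) \to N$, which is a smooth spin $8$-manifold. By \eqref{E:chE} and the Atiyah--Singer theorem, the Dirac operator twisted by $E$ has index
\[
\frac{u[N]}6 + \frac{p_1(N)[N]}{24} + \frac{p_1(\zeta)[N]}{24}\; =\; \frac{u[N]}6 + \frac{\sign N}8\, \pm\, \deg(N \to B).
\]
This index is even, because spinors in dimension eight are real and $E$ is quaternionic. The second term on the right is even by Rohlin's theorem, and the third is odd.
\end{proof}

Propositions \ref{P:zero} and \ref{P:six} contradict each other, and Theorem \ref{T:family} follows. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Estimates for instantons}\label{S:estimates}
It remains to prove Propositions \ref{P:compact} and \ref{P:degree}. As in Section \ref{S:complex}, constants depend only on the bi-Lipschitz constants of $\Sigma$.

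\subsection{Gauge fixing}
Uhlenbeck's lemma is not directly available on $\Sigma$. We derive a substitute from its five-dimensional version. On a Euclidean ball $P \subset \R^5$ define the Morrey norms
\[
\|v\|_{M^k}^k\; =\; \sup_{z,\,\rho}\; \frac 1\rho \int_{P \,\cap\, B(z,\rho)} |v|^k.
\]
The Riesz potential $I_5$, with kernel $|z - z'|^{-4}$, is bounded from $M^2$ to $M^4$; see \cite{adams}. Meyer and Rivi\`ere \cite{MR}, and independently Tao and Tian \cite{TT}, proved the following. A smooth connection on $P$ for which $\|F\|_{M^2}$ is small enough has a gauge in which $d^*a = 0$, the normal component of $a$ vanishes on $\p P$, and
\[
\|\nabla a\|_{M^2} + \|a\|_{M^4}\; \le\; C\,\|F\|_{M^2}.
\]

\begin{lemma}\label{L:gauge}
There is an $\ep_0 > 0$ such that any connection on $\Sigma$ with $\|F\|_{L^2(B(x,cr))} < \ep_0$ has a trivialization over $B(x,r)$ in which
\[
\|a\|_{L^{s^*}(B(x,r))}\; \le\; C\,\|F\|_{L^s(B(x,cr))}\qquad\text{for}\quad 2 \le s \le p_1.
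\]
\end{lemma}

\begin{proof}
Pull the connection back to the ball $P$ of Lemma \ref{L:poincare}. Its curvature satisfies $\|F\|_{M^2} \le C\ep_0$. There is a trivialization over a neighborhood of $P$ in which $a \in M^q$ and $da \in M^p$. Let $a_\delta$ be the mollifications of $a$. Their curvatures differ from the mollified curvature by $a_\delta \wedge a_\delta - (a \wedge a)_\delta$. This term is bounded in $M^{q/2}$ and tends to zero in $L^2$, so it tends to zero in $M^2$.

Apply the theorem quoted above to $a_\delta$ and pass to a weak limit. We obtain a gauge on $P$, in which the connection form will again be called $a$, with $\|a\|_{M^4} \le C\ep_0$ and $a = T_P\, da$. Hence
\[
|a|\; \le\; C\, I_5(|F| + |a|^2).
\]

On $B(x,cr) \subset \Sigma$, solve the equation $v = C'\, I(|F| + v^2)$ by iteration starting from zero. For small $\ep_0$ the iteration converges, and $\|v\|_{L^{s^*}} \le C\,\|F\|_{L^s}$. By \eqref{E:kernel} we can choose $C'$ so that the pull-back of $v$ to $P$ satisfies $v \ge C\,I_5(|F| + v^2)$. The function $v' = \max(|a| - v,0)$ then obeys
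\[
v'\; \le\; C\, I_5\big((|a| + v)\,v'\big).
\]
So $\|v'\|_{M^4} \le C\ep_0\,\|v'\|_{M^4}$, which forces $v' = 0$. Thus $|a| \le v$.

In particular, the new trivialization differs from those pulled back from $\Sigma$ by maps with derivative in $L^q(P)$. Its restriction to almost any slice $B(x,r) \times \{t\}$ is therefore of class $\Omega^0$, and has the required properties.
\end{proof}

\begin{lemma}\label{L:higher}
If in addition the connection is anti-self-dual and $\ep_0$ is small enough, then
\[
\|F\|_{L^{p_1}(B(x,r/2))}\; \le\; C\,r^{4/p_1 - 2}\,\|F\|_{L^2(B(x,cr))}.
\]
\end{lemma}

\begin{proof}
Work in the gauge of Lemma \ref{L:gauge}, and let $\omega = \chi F$ for a cut-off function $\chi$ supported in $B(x,r)$. Since $\omega = dT\omega + Td\omega$ and $\pi^+\omega = 0$, the Bianchi identity gives
\[
\omega\; =\; (1 - dQ\,\pi^+)\,T\,d\omega\; =\; (1 - dQ\,\pi^+)\,T\,\big(d\chi \wedge F - [a \wedge \omega]\big).
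\]
The operator $\omega \mapsto T[a \wedge \omega]$ has norm at most $C\|a\|_{L^4}$ on both $L^2$ and $L^{p_1}$. So this equation for $\omega$ has a unique solution in $L^2$, and the solution lies in $L^{p_1}$ with the stated bound.
\end{proof}

\subsection{Compactness}
\begin{proof}[Proof of Proposition \ref{P:compact}]
Let $A_n$ be balanced instantons. After passing to a subsequence, we may regard them as connections on one rough sphere, anti-self-dual for metrics converging in $L^\infty$. We may also assume that the probability measures $\mu_n = |F_{A_n}|^2/8\pi^2$ converge to a measure $\mu$.

We first show that $\mu(\{x\})$ is an integer for each $x$. Choose $r_n \to 0$ so slowly that $\mu_n(B(x,kr_n)) \to \mu(\{x\})$ for every $k > 0$. Dilate a chart of $\Sigma \times \R$ about $(x,0)$ by the factor $1/r_n$. Along a subsequence, the images of $\{x\} \times \R$ converge to a bi-Lipschitz line in $\R^5$. By general position, the complement of this line is simply connected.

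Near each point of the complement, Lemmas \ref{L:gauge} and \ref{L:higher} provide gauges in which the rescaled connection forms tend to zero in $L^q$. The transition functions are pulled back from $\Sigma$ and $q > 4$, so they subconverge uniformly to a locally constant cocycle. This cocycle is a coboundary. We can therefore patch the gauges over any compact subset of the complement, as in \cite[Section 4.4]{DK}.

Restricting to a suitable slice, we obtain a gauge on the annulus $B(x,2r_n) - B(x,r_n)$ in which $\|a_n\|_{L^4} \to 0$. Cut the connection off to zero across the annulus. This gives a connection on a bundle over $\Sigma$ whose Chern--Weil integral tends to $\mu(\{x\})$. So $\mu(\{x\})$ is an integer.

If $\mu(\{x\}) = 1$, then $m(A_n)$ tends to the unit vector $g(x)$, which is impossible. Hence $\mu$ has no atoms, and Lemmas \ref{L:gauge} and \ref{L:higher} apply on a fixed finite cover of $\Sigma$. Patching again, we may write $A_n = A + b_n$, where $b_n \to 0$ weakly in $L^{p_1^*}$ and $d_A b_n \to 0$ weakly in $L^{p_1}$.

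By compactness, $T_E b_n \to 0$ uniformly, and the last two terms in \eqref{E:parametrix} tend to zero in $L^q$. After the gauge transformations $\exp(T_E b_n)$ we therefore have $b_n \to 0$ in $L^q$. The anti-self-duality equation now shows that $F_A^+ = 0$ and that $d_A^+ b_n \to 0$ in $L^p$. By \eqref{E:elliptic}, $b_n \to 0$ in $\Omega^1$.
\end{proof}

\subsection{Counting balanced instantons}
The argument is a simple case of Taubes' gluing construction \cite{taubes1}.

\begin{proof}[Proof of Proposition \ref{P:degree}]
By Proposition \ref{P:compact}, the count does not change under deformations of the metric and of $g$. Choose an admissible metric which is flat on a coordinate ball in $\Sigma^\circ$, and let $D$ be the complement of a smaller concentric ball. For small $\lambda$, inversion and scaling identify $\Sigma$ conformally with a space $\Sigma_\lambda$. This space is the round sphere in which a ball $B_\lambda$ of radius $\lambda$ about the pole is replaced by a rescaled copy of $D$.

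By the Schoenflies theorem, $D$ is homeomorphic to a ball relative to a collar. Apply Theorem \ref{T:sullivan} to $D \times S^1$, lift to $D \times \R$, and rescale. We obtain uniformly bi-Lipschitz maps
\[
\Phi_\lambda: \Sigma_\lambda \times \R \to S^4 \times \R
\]
equal to the identity outside $B_\lambda \times \R$. Thus all our estimates are uniform in $\lambda$. Moreover, the kernel of $T$ on $\Sigma_\lambda$ agrees with that on the round sphere when both variables are outside $B_\lambda$. We take $g$ to be the identity outside $B_\lambda$, and to map $D$ into $B_\lambda$.

On the round sphere there is exactly one balanced instanton $A_0$, and it is a regular zero of $(F^+,m)$; this follows from the description of the charge one moduli space in \cite{DK}. Take $E$ to be its adjoint bundle. Change $T_E$ by a finite rank operator so that $T_E\, d_{A_0}$ is invertible. We choose this operator to depend only on values away from the pole, and to have values constant near the pole, so that it makes sense on $\Sigma_\lambda$. Then $D_0 = (T_E,d_{A_0}^+,dm)$ is invertible.

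Cut $A_0$ off in a radial gauge so that it is trivial on $B_{2\lambda}$. This gives a connection $A_\lambda$ on $\Sigma_\lambda$ for which $\|F^+\|_{L^p}$ and $m$ tend to zero with $\lambda$. The corresponding operator $D_\lambda$ has index zero.

We claim that $D_\lambda$ is uniformly invertible for small $\lambda$. Otherwise there are $b_\lambda$ of unit norm with $D_\lambda b_\lambda \to 0$ as $\lambda \to 0$. A weak limit $b$ on the complement of the pole extends to an element of $\Omega^1$ on $S^4$. It satisfies $D_0 b = 0$, so it is zero. Now
\[
b_\lambda - d_{A_\lambda} \sum_i \varphi_i T(\varphi_i b_\lambda)\; =\; \sum_i\; \varphi_i\, Td(\varphi_i b_\lambda) - (\varphi_i a_i + d\varphi_i)\,T(\varphi_i b_\lambda).
\]
The right hand side tends to zero in $L^{q'}$ by the description of the kernel of $T$. So does the second term on the left, since $D_\lambda b_\lambda \to 0$. Hence $b_\lambda \to 0$ in $L^{q'}$, contradicting \eqref{E:elliptic}.

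By the inverse function theorem, for small $\lambda$ there is exactly one balanced instanton $A_\lambda + b$ with $T_E b = 0$ and $b$ in a ball of fixed size. It is a regular zero.

It remains to exclude other solutions. Consider balanced instantons on $\Sigma_\lambda$ with $\lambda \to 0$. The proof of Proposition \ref{P:compact} applies to them, with $r_n$ chosen much larger than $\lambda$ when $x$ is the pole. The limit is a balanced instanton on the round sphere, so it is $A_0$. The same proof then shows that the instantons are gauge equivalent to $A_\lambda + b_\lambda$ with $\|b_\lambda\|_{\Omega^1} \to 0$.

Finally, $\|\phi\|_{\Omega^0} \le C\,\|d_{A_\lambda}\phi\|_{L^q}$ uniformly in $\lambda$, because $A_0$ is irreducible away from the pole. Applying the bound for $D_\lambda^{-1}$ to $d_{A_\lambda}\phi$, we see that $T_E\, d_{A_\lambda}$ is uniformly invertible. A further small gauge transformation therefore arranges $T_E b_\lambda = 0$. So the count is one for small $\lambda$.
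\end{proof}

\end{document}
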